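# Sparks, Knot Concordance and the Topological Invariance of Helicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold asked whether the helicity of a divergence-free vector field on the 3-sphere is invariant under volume-preserving homeomorphisms. Edtmair and Seyfaddini proved this for fields without zeros. It is proved here for all $C^1$ fields, with no condition on the zero set.

As in the Harvey–Lawson–Zweck theory of sparks, the flux form is compared with an integral cycle, in this case a link made of closed-up orbits. An asymptotic formula recovers the helicity from a concordance invariant of this link, built from the Ozsváth–Stipsicz–Szabó function $\Upsilon$. Unlike the linking number, the invariant is almost blind to braiding in thin tubes. It therefore survives conjugation by a homeomorphism.

**Table of Contents**

0. Introduction
1. Sparks and Linking
2. An Invariant of Links
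3. Braids
4. Resolutions of Polygonal Cycles
5. The Asymptotic Formula
6. Topological Invariance
7. Some Historical Remarks

## §0. Introduction

In 1973 V. I. Arnold interpreted the helicity of a divergence-free vector field as the average linking number of its trajectories [A₁]. If $X$ preserves a volume form $\mu$ on $S^3$ and $\iota_X\mu=da$, the **helicity** is
$$H(X)=\int_{S^3}a\wedge da .$$
Linking numbers are topological, and Arnold asked whether $H$ is invariant under volume-preserving homeomorphisms ([A₂, Problem 1973-23]; see also [AK], [G]). The difficulty is that trajectories must be closed up before they can be linked. A homeomorphism may wind the short closing arcs around the other trajectories without any bound.

Gambaudo and Ghys obtained a positive answer for suspensions of disk maps [GG₁]. Edtmair and Seyfaddini [ES] then treated exact fields **without zeros** on any closed 3-manifold. To our knowledge the case of fields with zeros has remained open. We answer Arnold's question in full.

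**Main Theorem.** *Let $X$ and $Y$ be $C^1$ vector fields on $S^3$ preserving volume forms $\mu$ and $\mu'$. If an orientation-preserving homeomorphism conjugates their flows and carries $\mu$ to $\mu'$, then $H(X)=H(Y)$.*

The zero set is arbitrary. The statement proved in §6 also covers fields on domains in $\mathbf R^3$, and the proof shows that the asymptotic linking number of almost every pair of orbits is preserved.

Our setting can be described in the de Rham–Federer theory of Harvey, Lawson and Zweck [HLZ]. A **spark** is a current $a$ with
$$da=\phi-R,$$
where $\phi$ is a smooth form and $R$ an integral cycle. This equation puts forms and cycles on the same footing. On $S^3$ a single pairing, recalled in §1, gives helicity on the forms and linking number on the cycles. We take $\phi=T\iota_X\mu$ with $T$ large, and for $R$ a link $\gamma$ of closed-up orbits, chosen so that $a$ can be taken of size $o(T)$. The aim is to compute the pairing of $\phi$ with itself from the isotopy class of $R$ alone.

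In §2 we introduce link invariants $\rho_t$, for $0<t\le1$, which change by at most $t$ under a saddle move. In §3 we establish their two decisive properties:

- Inserting *any* braid on $n\le 2/t$ strands changes $\rho_t$ by only $O(tn)$.
- A crossing of two bands of $m$ and $m'$ strands contributes $\pm t^2mm'/4$, up to a linear error.

Thus $\rho_t$ counts crossings at large scales and ignores them at small ones. In §§4 and 5 we deduce that
$$H(X)=\lim_{k\to\infty}\frac{4}{k^2}\,\rho_{k/T}(\gamma),$$
provided $T$ is large enough in terms of $k$. The zeros of $X$ enter here, and they are handled by deforming $\gamma$ through a hierarchy of grids. In §6 we show that closing up the orbits before or after applying the homeomorphism changes $\rho_{k/T}$ by only $O(k)$. This proves the theorem.

We do not treat other closed 3-manifolds, nor the extension of helicity to non-differentiable flows which is also constructed in [ES].

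All links are oriented and tame, and all cobordisms are smooth oriented surfaces in $S^3\times[0,1]$. By Moise [M], links which correspond under an orientation-preserving homeomorphism of $S^3$ have the same smooth isotopy type.

## §1. Sparks and linking

Let $G$ be the Green operator of the round sphere. Every closed current $J$ of degree 2 satisfies $J=d(d^*GJ)$. When $J$ is an integral cycle, $-d^*GJ$ is its **Hodge spark** [HLZ, §12]. The kernel of $d^*G$ can be viewed as a bilinear form $\mathcal G(x,y)$ on $T_xS^3\times T_yS^3$. It is smooth off the diagonal and is $O(\operatorname{dist}(x,y)^{-2})$.

Given a vector field $X$ and a measure $\mu$, write $X\mu$ for the current $\alpha\mapsto\int\alpha(X)\,d\mu$. It is closed when $\mu$ is invariant under the flow. We call a current **bounded** if it is a form with $L^\infty$ coefficients.

**Definition 1.1.** The **linking pairing** of bounded closed currents $J=X\mu$ and $J'=X'\mu'$ is
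$$\operatorname{Lk}(J,J')=\int d^*GJ\wedge J'=\iint\mathcal G(x,y)\big(X(x),X'(y)\big)\,d\mu(x)\,d\mu'(y).$$

For smooth forms this is a real lift of the duality pairing of [HLZ, §6], and $H(X)=\operatorname{Lk}(X\mu,X\mu)$. By Stokes' theorem the pairing is symmetric and independent of the choice of primitive. For currents with compact support in $\mathbf R^3\subset S^3$ it is the Gauss integral (cf. [AK], [V])
$$\operatorname{Lk}(J,J')=\frac1{4\pi}\iint\frac{\det(X(x),X'(y),x-y)}{|x-y|^3}\,d\mu(x)\,d\mu'(y).\tag{1.2}$$
The bound on $\mathcal G$ gives
$$|\operatorname{Lk}(J,J')|\le C\|J\|_{L^\infty}\|J'\|_{L^1}.\tag{1.3}$$

On a pair of straight segments the integrand in (1.2) has constant sign, and the integral is at most 1 in absolute value. It vanishes if the segments are coplanar. Hence (1.2) also defines $\operatorname{Lk}(c,c)$ for every polygonal cycle $c$.

**Lemma 1.4.** *Let $c_k$ be cycles in a fixed ball of $\mathbf R^3$, each a sum of oriented segments of length at most $A\ell_k$, where $\ell_k\to0$. Repetitions are allowed. Suppose that at most $AT_kr^3/\ell_k$ of the segments meet any ball of radius $r\ge\ell_k$. If $c_k/T_k\to J$ weakly, then*
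$$T_k^{-2}\operatorname{Lk}(c_k,c_k)\to\operatorname{Lk}(J,J).$$

**Proof.** The length of $c_k$ in a ball of radius $r\geq \ell_k$ is $O(T_kr^3)$, so $J$ is bounded. There are $O(T_k^2\ell_k)$ pairs of segments at distance at most $\ell_k$, and each contributes at most 1. For the other pairs, summation over dyadic shells shows that the region $|x-y|\le r$ contributes $O(T_k^2r)$ in absolute value. The same region contributes $O(r)$ to $\operatorname{Lk}(J,J)$. Away from the diagonal the kernel is continuous and weak convergence applies. Now let $r\to0$. ∎

## §2. An invariant of links

The following is all that we use from knot Floer homology. Parts (a)–(c) are due to Ozsváth, Stipsicz and Szabó [OSS], and part (d) to Feller and Krcatovich [FK]. Let $K_{p,q}$ denote the positive torus knot and $g_4$ the smooth slice genus.

**Theorem 2.1.** *Each knot $K\subset S^3$ has an associated piecewise linear function $\Upsilon_K$ on $[0,1]$ with the following properties.*

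(a) *$K\mapsto\Upsilon_K(t)$ is a homomorphism on the smooth concordance group, and it changes sign under mirror image.*

(b) *$|\Upsilon_K(t)|\le t\,g_4(K)$.*

(c) *$\Upsilon_{K_{n,n+1}}(t)=-i(i+1)-\frac12n(n-1-2i)t$, where $i=\lfloor nt/2\rfloor$.*

(d) *$\Upsilon_{K_{n,nN+1}}=N\,\Upsilon_{K_{n,n+1}}$ for $N\geq1$.*

Fix $0<t\le1$ and set
$$\rho(K)=\rho_t(K)=\Upsilon_K(t)-t\,\Upsilon_K'(0).$$
If $F$ is a connected cobordism between knots $K$ and $K'$, then (a) and (b) give
$$|\rho(K)-\rho(K')|\le-t\chi(F).\tag{2.2}$$

**Definition 2.3.** For a non-empty link $L$ put
$$\rho(L)=\inf\{\rho(K)-t\chi(F)\},$$
where $K$ ranges over knots and $F$ over connected cobordisms from $K$ to $L$. Put $\rho(\emptyset)=0$.

By (2.2) this agrees with the previous definition on knots. The infimum is finite, as one sees by composing $F$ with a fixed connected cobordism from $L$ to a knot and applying (2.2).

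**Lemma 2.4.** *Let $L$ and $L'$ be non-empty links.*

(i) *If $F$ is a cobordism from $L$ to $L'$, and $\nu$ of its components fail to meet both ends, then $|\rho(L)-\rho(L')|\le t(2\nu-\chi(F))$. In particular a saddle move changes $\rho$ by at most $t$.*

(ii) *If $L'$ has $n$ components, the split union satisfies $|\rho(L\sqcup L')-\rho(L)-\rho(L')|\le2tn$.*

**Proof.** After adding at most $\nu$ tubes, every component of $F$ meets $L$. Composition with $F$ then preserves connectedness, so $\rho(L')\le\rho(L)+t(2\nu-\chi(F))$. Part (i) follows by symmetry.

Let $K$ be a knot. Summing a connected cobordism with $K\times[0,1]$ along an arc gives $\rho(L\#K)\le\rho(L)+\rho(K)$. Apply this also to $L\#K$ and the concordance inverse of $K$. Since $\rho$ is a concordance invariant by (i), we get $\rho(L\#K)=\rho(L)+\rho(K)$. Now $n-1$ saddles turn $L'$ into a knot $K$, and one more turns $L\sqcup K$ into $L\#K$. This gives (ii). ∎

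For a tangle $b$ in a ball $B\subset S^3$, let $\bar b$ be its reflection in $\partial B$ with the orientation reversed.

**Proposition 2.5 (Excision).** *Let $a$ and $b$ be tangles in $B$ with the same oriented endpoints and with $N$ components altogether. If $x$ is any tangle outside $B$ which closes them up, then*
$$|\rho(a\cup x)-\rho(b\cup x)-\rho(a\cup\bar b)|\le CtN$$
*for an absolute constant $C$.*

**Proof.** We may assume $N\ge1$. Adding a split unknot changes $\rho$ by at most $t$, so we may also assume $x\neq\emptyset$.

Let $P$ be the set of endpoints and $E$ a hexagon. From the 4-sphere $\partial(B\times E)$ remove the interiors of the three balls $B\times e$, where $e$ runs over alternate sides of $E$. Over the other three sides place the products of an interval with $a$, $b$ and $\bar x$. Together with $P\times E$ these form an oriented surface $F$ with $\chi(F)=-|P|/2$.

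Drill out an arc which misses $F$ and joins the two boundary spheres meeting $b$. Then $F$ becomes a cobordism from $a\cup x$ to $(b\cup x)\sqcup(a\cup\bar b)$. Only the components coming from closed components of $b$ fail to meet both ends. Apply Lemma 2.4. ∎

## §3. Braids

We write $\hat\beta$ for the closure of a braid $\beta$. Inserting or deleting a letter of a braid word is a saddle move. The first result is essentially contained in [FK], and its proof is the argument of Rudolph [R] and Livingston [L].

**Proposition 3.1.** *If $\beta$ has $n$ strands and $tn\le2$, then $|\rho(\hat\beta)|\le2tn$.*

**Proof.** After inserting fewer than $n$ letters we may assume that $K=\hat\beta$ is a knot. It remains to prove $|\rho(K)|\le tn$.

Let $e$ be the exponent sum of $\beta$. Delete the negative letters, and insert positive ones to reach $(\sigma_1\cdots\sigma_{n-1})^{nN+1}$ with $N$ large. This gives a cobordism from $K$ to $K_{n,nN+1}$ of genus $\frac12\big((n-1)(nN+1)-e\big)$. For $0<s\le t$, Theorem 2.1 gives $-\Upsilon_{K_{n,nN+1}}(s)/s=\frac12Nn(n-1)$, and hence
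$$-\Upsilon_K(s)/s\ge\tfrac12(e-n+1).$$
The mirror image gives the upper bound $\frac12(e+n-1)$. Compare $s=t$ with $s\to0$. ∎

Let $B$ be a convex body in a coordinate chart and $\lambda$ an affine function. A tangle in $B$ is **ascending** if it consists of arcs along each of which $\lambda$ increases strictly from a negative to a positive value.

**Corollary 3.2.** *Suppose two links agree outside $B$. Suppose that inside $B$ both are ascending for the same $\lambda$, with $n\le2/t$ arcs. Then their invariants $\rho$ differ by at most $Ctn$.*

**Proof.** Let $D_z$ be the union of the slice $B\cap\{\lambda=z\}$ and the part of $\partial B$ between the levels $0$ and $z$. These disks have a common boundary and sweep out $B$. Each meets every ascending arc exactly once. After adding a collar to $B$ we can make their interiors disjoint. Together with their reflections they are then the pages of an open book with unknotted binding. Thus, if $a$ and $b$ are the two tangles, $a\cup\bar b$ is a closed $n$-braid. Apply 2.5 and 3.1. ∎

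Let $\sigma_{m,m'}$ be the positive braid in which a flat band of $m$ strands crosses a flat band of $m'$ strands once.

**Proposition 3.3.** *For all $m$ and $m'$,*
$$\rho\big(\widehat{\sigma_{m,m'}^{\pm1}}\big)=\pm\tfrac14t^2mm'+O\big(t(m+m')\big).$$

**Proof.** Put $y=nt/2$ and $i=\lfloor y\rfloor$. By 2.1(c),
$$\rho(K_{n,n+1})=y^2-(y-i)^2-i=\tfrac14t^2n^2+O(tn).$$
The closure of the full twist $\Delta_n^2$ differs from $K_{n,n+1}$ by $n-1$ saddles, so it satisfies the same estimate.

Now let $n=m+m'$. By 2.5 the conjugation-invariant function $\beta\mapsto\rho(\hat\beta)$ on $n$-strand braids is additive up to $O(tn)$. We have
$$\Delta_n^2=\sigma_{m,m'}\,\sigma_{m',m}\,\Delta_m^2\,\Delta_{m'}^2,$$
where the last two factors twist the two bands separately. Moreover the half twist $\Delta_n$ conjugates $\sigma_{m,m'}$ to $\sigma_{m',m}$. Since $n^2-m^2-m'^2=2mm'$, the result follows for $\sigma_{m,m'}$. Additivity gives it for the inverse. ∎

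## §4. Resolutions of polygonal cycles

Let $c=\sum m_e\,e$ be an integral polygonal cycle in $\mathbf R^3$. We assume that its edges meet only at common endpoints and are oriented so that $m_e>0$. Projection along a generic unit vector $u$ gives a diagram. Its **writhe** $\operatorname{wr}_u(c)$ is the sum over all crossings of $\pm m_em_{e'}$, with the usual signs. The Gauss integrand is the Jacobian of the direction map, so
$$\frac1{4\pi}\int_{S^2}\operatorname{wr}_u(c)\,du=\operatorname{Lk}(c,c).\tag{4.1}$$

**Definition 4.2.** Surround each vertex by a small cylinder with axis $u$, which the edges leave through its side. Outside the cylinders replace each edge $e$ by $m_e$ close parallel copies, lying side by side in the projection. In each cylinder join the incoming strands to the outgoing ones by arcs whose projections are simple and disjoint. Any link obtained in this way is a **resolution** of $c$.

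Such arcs exist because $c$ is a cycle: join an adjacent incoming and outgoing pair, and repeat. Their heights in the direction $u$ do not affect the link type.

**Proposition 4.3.** *Every resolution $L$ of $c$ satisfies*
$$\Big|\rho(L)-\tfrac14t^2\operatorname{wr}_u(c)\Big|\le Ct\Big(\sum_em_e+\sum_{\rm crossings}(m_e+m_{e'})\Big).$$

**Proof.** Near each crossing, $L$ is one of the braids in Proposition 3.3. Replace it by the trivial braid. By 2.5 and 3.3 this subtracts $\pm\frac14t^2m_em_{e'}+O(t(m_e+m_{e'}))$ from $\rho$.

At the end we have an unlink. Each of its components either passes through a former crossing or was a component of $L$. The number of components is therefore bounded by the quantity in parentheses, and 2.4(i) completes the proof. ∎

**Lemma 4.4.** *Let $c$ and $c'$ be cycles on the same polygonal graph, with $c-c'$ supported in the interior of a round ball $B$. Suppose that at most $N$ edges of each meet $B$, all with multiplicity at most $m$. Then for each resolution $L$ of $c$ there is a resolution $L'$ of $c'$ with*
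$$|\rho(L)-\rho(L')|\le C_N(tm+t^2m^2).$$

**Proof.** Enlarge $B$ slightly so that its boundary is in general position. Choose $L'$ to agree with $L$ outside $B$. The tangles $a=L\cap B$ and $b=L'\cap B$ have $O(Nm)$ components.

Cut off the edges just outside $B$. Join their loose ends to a single new vertex by generic polygonal paths outside $B$, each with a bounded number of segments and with the multiplicity of its edge. This produces two cycles with $O(N)$ edges. They have resolutions $a\cup y$ and $b\cup y$ for the same tangle $y$. By 4.3 both have $|\rho|\le C_N(tm+t^2m^2)$. Applying 2.5 twice gives
$$\rho(L)-\rho(L')=\rho(a\cup y)-\rho(b\cup y)+O(tNm).\qquad∎$$

## §5. The asymptotic formula

Let $X$ be a bounded Lipschitz vector field on $\mathbf R^3$. The links in this section carry piecewise $C^1$ parametrizations, and we call the parameter time. The index $k$ runs through an unbounded set of positive integers.

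**Definition 5.1.** Let $\gamma_k$ be links in a fixed ball, and let $T_k\ge k$. We say that $(\gamma_k,T_k)$ **approximates** a current $J$ **along** $X$ if:

(i) $X\ne0$ on $\gamma_k$, and $|\dot\gamma_k-X(\gamma_k)|\le\frac1{100}|X(\gamma_k)|$;

(ii) the time spent by $\gamma_k$ in any ball of radius $r\ge1/k$ is at most $AT_kr^3$, with $A$ independent of $k$;

(iii) $\gamma_k/T_k\to J$ weakly as currents.

When $J$ is smooth, (iii) says that there are sparks $a_k$ with $da_k=T_kJ-\gamma_k$ and $a_k/T_k\to0$.

**Theorem 5.2.** *If $(\gamma_k,T_k)$ approximates $J$ along $X$, then*
$$\lim_{k\to\infty}\frac4{k^2}\,\rho_{k/T_k}(\gamma_k)=\operatorname{Lk}(J,J).$$

**Proof.** We drop the index and put $t=k/T$ and $\delta=1/100$. Constants $C$ depend only on $X$, $A$ and the fixed ball. Set
$$\epsilon=\epsilon_0k^{-1/2},$$
where $\epsilon_0$ is a small constant chosen in Step 2. Fix a large number $\Lambda$, and let $\ell$ be the power of 2 in $[\Lambda\epsilon,2\Lambda\epsilon)$. We assume throughout that $k$ is large.

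*Step 1. A hierarchy of polygonal cycles.* By (i), $|\frac d{ds}X(\gamma(s))|\le C|X(\gamma(s))|$. Thus $X(\gamma)$ has relative variation $O(s)$ over a short time $s$. In particular the periods of the components of $\gamma$ are bounded below.

Divide the components into time intervals of length between $\epsilon$ and $2\epsilon$. Let $V$ be the set of division points and $v^+$ the successor of $v$. Put $x_v=\gamma(v)$ and $w_v=|X(x_v)|$. By (ii),
$$\#V\le CT/\epsilon,\qquad\#\{v:x_v\in B(x,r)\}\le CTr^3/\epsilon\quad\text{for }r\ge\epsilon.\tag{5.3}$$
Let $r_v$ be the power of 2 in $(\delta\epsilon w_v/4,\ \delta\epsilon w_v/2]$. Then $r_v\le\ell$, the ratio $r_{v^+}/r_v$ lies in $[\frac12,2]$, and $|x_{v^+}-x_v|\le Cr_v$.

We shall use the following observation, valid for any fixed $C_1$:
$$\text{if }\ r_{v'}\le r\ \text{ and }\ |x_v-x_{v'}|\le C_1(r+r_v),\quad\text{then }\ r_v\le4r.\tag{5.4}$$
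Indeed, the Lipschitz condition gives $r_v\le2r_{v'}+O(\epsilon)(r+r_v)$.

Translate the standard dyadic grids by a common vector, chosen uniformly at random in $[0,\ell]^3$. For each power of two $r\le\ell$, let $Q_r(v)$ be the cube of side $\max(r,r_v)$ containing $x_v$. Call $v$ **active at scale** $r$ if $r_v\le4r$ and $Q_r(v)\ne Q_r(v^+)$. This happens with probability at most $Cr_v/r$. Summing over $r\geq r_v/4$ and using Markov's inequality, we can fix the translation so that
$$\sum_{r\le\ell}\#\{v\text{ active at scale }r\}\le CT/\epsilon,\qquad\#\{v\text{ active at scale }\ell\}\le CT/\ell.\tag{5.5}$$

Choose a point $q(Q)$ in each cube that occurs, with no four points coplanar. Define the integral cycles
$$c_r=\sum_{v\in V}\big[\,q(Q_r(v)),\ q(Q_r(v^+))\,\big].$$
For small $r$ neither $Q_r(v)$ nor $c_r$ depends on $r$, and we denote them by $Q(v)$ and $c_0$. Fix a generic direction $u$.

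*Step 2. From $\gamma$ to a resolution of $c_0$.* Parametrize the edge of $c_0$ belonging to $v$ linearly by $[v,v^+]$. On this interval $|\dot\gamma-X(x_v)|\le2\delta w_v$, and the endpoints have been moved by at most $\delta\epsilon w_v$. So the velocity along the edge is within $4\delta w_v$ of $X(x_v)$, and the edge stays within $7\delta\epsilon w_v$ of $\gamma$. All edges at a vertex $q$ therefore point nearly in the direction $X(q)$. In particular there is no cancellation in $c_0$.

Let $L_0$ be a resolution of $c_0$ with very narrow bands, and assign the strands of each band to the corresponding elements $v$. Form a second link $\gamma'$ from the same strands by joining the strand of $v$ to that of $v^+$ with a chord in the vertex cylinder. We bend the chords slightly to make them disjoint.

At a vertex $q$ let $\lambda(y)=\langle y-q,X(q)\rangle$. Since $u$ is generic, we may take the two ends of the cylinder to be level sets of $\lambda$, and choose the heights in $L_0$ so that its arcs are ascending. The chords are ascending too. Thus $L_0$ and $\gamma'$ differ by replacements of ascending tangles. These have $\#V$ arcs in all, and by (5.3) each has at most $CT\epsilon^2$ arcs.

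If the cylinders are small, $\gamma'$ has a parametrization satisfying
$$|\dot\gamma'-X(x_v)|\le5\delta w_v,\qquad|\gamma'-\gamma|\le8\delta\epsilon w_v\qquad\text{on }[v,v^+].$$
For $S\subset V$ let $\chi_S$ be the piecewise affine function of time equal to 1 on $S$ and 0 on $V-S$. Put
$$\gamma_S=\gamma+\chi_S\,(\gamma'-\gamma).$$
Since $|\dot\chi_S|\le1/\epsilon$, the velocity of $\gamma_S$ on $[v,v^+]$ is within $w_v/5$ of $X(x_v)$. After a small generic perturbation of $\gamma'$, all the curves $\gamma_S$ are embedded.

We pass from $\gamma_\emptyset=\gamma$ to $\gamma_V=\gamma'$ one cube at a time. At the step for $Q=Q(v')$ we add to $S$ all $v$ with $Q(v)=Q$. This changes the curve only inside a double cone
$$B_Q=\{y:|\lambda(y)|+\operatorname{dist}(y,\text{axis})\le Cr_{v'}\}.$$
Here the axis passes through $x_{v'}$ in the direction $X(x_{v'})$, and $\lambda$ is the coordinate along it, centered at $x_{v'}$. We take the radius to be generic.

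Suppose that the piece of curve over $[v,v^+]$ meets $B_Q$. By (5.4), $|x_v-x_{v'}|\le Cr_{v'}$, and so
$$X(x_v)=X(x_{v'})+O(\epsilon w_{v'}).$$
The piece therefore makes an angle of less than $45^\circ$ with the axis. It follows that every strand enters $B_Q$ through the lower cone and leaves through the upper one. The tangles before and after the step are thus ascending.

Let $n_Q$ be their number of arcs. Each piece meets $B_Q$ in a connected set, so $n_Q\le CT\epsilon^2$ by (5.3). Each piece meets only boundedly many $B_Q$, since the corresponding cubes have size comparable to $r_v$ and lie within $Cr_v$ of $x_v$. Hence $\sum n_Q\le C\#V$.

Now choose $\epsilon_0$ so small that $t\cdot CT\epsilon^2=C\epsilon_0^2\le2$. Corollary 3.2 then applies to all the replacements above, and gives
$$|\rho(\gamma)-\rho(L_0)|\le Ct\,\#V\le Ck/\epsilon.\tag{5.6}$$

*Step 3. From $c_0$ to $c_\ell$.* For $r<\ell$ we pass from $c_r$ to $c_{2r}$ one cube at a time. Let $Q$ be a cube of side $2r$ containing some $x_{v'}$ with $r_{v'}\le r$. The step for $Q$ moves the vertices belonging to its eight children to $q(Q)$. Degenerate edges stay degenerate, and the cycle changes only in a ball $B$ of radius $Cr$ about $q(Q)$.

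At every intermediate stage the edge belonging to $v$ lies within $C(r+r_v)$ of $x_v$. If it meets $B$, then $r_v\le4r$ by (5.4). Its endpoints then belong to cubes of side between $r$ and $8r$ lying within $Cr$ of $Q$. So only boundedly many distinct edges meet $B$. Their multiplicities are at most the number $m_Q$ of those $v$ which are active at scale $r$ and have $x_v$ within $Cr$ of $Q$. By (5.3) and (5.5),
$$tm_Q\le Ck\ell^3/\epsilon\le C\Lambda^3,\qquad\sum_{r,Q}m_Q\le CT/\epsilon.$$
Applying Lemma 4.4 at each step, we obtain a resolution $L_\ell$ of $c_\ell$ with
$$|\rho(L_0)-\rho(L_\ell)|\le C\Lambda^3k/\epsilon.\tag{5.7}$$

*Step 4. The limit.* The cycle $c_\ell$ has at most one vertex in each cube of side $\ell$, and its edges have length at most $C\ell$. Hence each edge crosses at most $C/\ell$ others in the projection. By (5.5) the sum of the multiplicities is at most $CT/\ell$. Proposition 4.3 gives
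$$\big|\rho(L_\ell)-\tfrac14t^2\operatorname{wr}_u(c_\ell)\big|\le Ck/\ell^2.$$

Neither $c_\ell$ nor the constants depend on $u$. Combining this estimate with (5.6) and (5.7), and averaging over $u$ by (4.1), we find
$$\Big|\frac4{k^2}\rho(\gamma)-\frac1{T^2}\operatorname{Lk}(c_\ell,c_\ell)\Big|\le\frac{C\Lambda^3}{\sqrt k}+\frac C{\Lambda^2}.\tag{5.8}$$

The cycle $c_\ell-\gamma$ is a sum of $\#V$ loops of length at most $C\ell$. It therefore bounds a chain of mass at most $C\ell^2T/\epsilon$, which is $o(T)$ for fixed $\Lambda$. So $c_\ell/T\to J$ weakly. By (5.3), Lemma 1.4 applies, and $T^{-2}\operatorname{Lk}(c_\ell,c_\ell)\to\operatorname{Lk}(J,J)$. In (5.8) let $k\to\infty$ and then $\Lambda\to\infty$. ∎

**Note 5.9.** Near the zeros of $X$ there is no bound on the number of cubes or of scales. The argument works because the cost of a replacement is proportional to the number of strands involved, with no additive constant.

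Definition 5.1 also makes sense on the round sphere.

**Corollary 5.10.** *Let $X$ be a $C^1$ field on $S^3$, and suppose that $(\gamma_k,T_k)$ approximates $J$ along $X$. Suppose also that $\dot\gamma_k=X(\gamma_k)$ in a fixed neighborhood of some point $p$ with $X(p)\neq0$. Then the conclusion of Theorem 5.2 holds.*

**Proof.** Choose coordinates $(z,s)\in\mathbf R^2\times\mathbf R$, with $|z|,|s|\le1$, in this neighborhood, in which $X$ is a constant multiple of $\partial_s$. After moving $p$ we may assume that $p$ is the origin and that no $\gamma_k$ meets the axis $z=0$. For small $\eta>0$, push each point off the axis radially outward by the amount
$$\tfrac12\max\{0,\ \eta(1-|s|)-|z|\}.$$

This changes each $\gamma_k$ by an isotopy, and the new links miss a fixed neighborhood of $p$. Velocities change by $O(\eta)$, so (i) persists. The inverse of the pushing map is Lipschitz uniformly in $\eta$, so (ii) persists with a uniform constant. Every subsequence thus has a further subsequence along which the normalized currents converge to some $J_\eta$. This current is bounded uniformly in $\eta$, and it equals $J$ outside a set of volume $O(\eta^2)$.

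Project stereographically from $p$, which preserves (i) by conformality, and cut off $X$ near infinity. By Theorem 5.2 the limit of $4k^{-2}\rho$ along the subsequence is $\operatorname{Lk}(J_\eta,J_\eta)$. By (1.3) this equals $\operatorname{Lk}(J,J)+O(\eta^2)$. Let $\eta\to0$. ∎

## §6. Topological invariance

The Main Theorem is the case $\Omega=S^3$ of the following.

**Theorem 6.1.** *Let $X$ and $Y$ be $C^1$ vector fields on $S^3$ with flows $\varphi$ and $\psi$. Let $\Omega$ be a $\varphi$-invariant open set, and let $h$ be an orientation-preserving homeomorphism of $S^3$ with $h\varphi^s=\psi^sh$ on $\Omega$. Suppose that $\mu$ is a $\varphi$-invariant measure carried by $\Omega$, and that both $\mu$ and $\mu'=h_*\mu$ have bounded densities. Then*
$$\operatorname{Lk}(X\mu,X\mu)=\operatorname{Lk}(Y\mu',Y\mu').$$

We first treat measures whose orbits can all be closed up in two flow boxes.

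**Proposition 6.2.** *Any two distinct points of $\Omega$ at which $X\ne0$ lie in an invariant open set $W\subset\Omega$ such that Theorem 6.1 holds whenever $\mu$ is carried by $W$.*

**Proof.** Choose a flow box $U'=\Sigma'\times[-\theta',\theta']$ for $Y$, where $\Sigma'$ is a pair of closed transversal squares centered at the images of the two points. Choose a similar flow box $U=\Sigma\times[-\theta,\theta]\subset\Omega$ for $X$ at the points themselves, with $\theta\le\theta'/4$. If $\Sigma$ is small enough, then on $U$
$$h(z,s)=(g(z),\ s+f(z)),\qquad|f|<\theta/2,$$
with $f$ and $g$ continuous and $g(\Sigma)\subset\operatorname{int}\Sigma'$. The map $g$ is injective because $h$ is. Let $W$ be the union of the orbits meeting $\operatorname{int}\Sigma$.

Suppose that $\mu\ne0$ is carried by $W$. In $U$ write $\mu=\nu\times ds$. For a Borel set $D\subset\Sigma$ with first return time $R_D$, Kac's formula says that the restriction of $\mu$ to the orbits meeting $D$ is
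$$\int_D\int_0^{R_D(z)}\delta_{\varphi^s(z)}\,ds\,d\nu(z).\tag{6.3}$$

*Choice of orbit segments.* Given a large $k$, choose finitely many disjoint closed squares $D'_i\subset\Sigma'$, and then finitely many disjoint closed squares $D_j\subset\Sigma$, all of diameter at most $1/k$. We require that:

- each $g(D_j)$ lies in the interior of some $D_i'$;
- $f$ varies by at most $1/k$ on each $D_j$;
- the orbits missing every $\operatorname{int}D_j$ have $\mu$-measure at most $1/k$.

This is possible for two reasons. First, $\nu$ and $g_*\nu$ give no mass to lines, so the squares $D_j$ can be made to omit a set of arbitrarily small $\nu$-measure. Second, $R_\Sigma$ is $\nu$-integrable by (6.3).

Let $\mu_k$ be the restriction of $\mu$ to the orbits which meet some $\operatorname{int}D_j$. Let $\nu_k$ be the restriction of $\nu$ to the points $z$ which lie in some $\operatorname{int}D_j$ and whose orbits miss $\operatorname{int}D_{j'}$ for all $j'<j$. To such a point attach its orbit segment up to the first return to $\operatorname{int}D_j$. By (6.3), the time measures of these segments integrate against $\nu_k$ to give $\mu_k$.

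Choose $N$ points independently with law $\nu_k/\nu_k(\Sigma)$. Let $\alpha_k$ be the union of their segments, and put $T_k=N/\nu_k(\Sigma)$. Almost surely the points lie on distinct orbits, and $h(\alpha_k)$ misses the sides of the boxes
$$U'_i=D'_i\times[-\theta',\theta'].$$

By the law of large numbers, the time measure of $\alpha_k$ divided by $T_k$ tends weakly to $\mu_k$ as $N\to\infty$. That of $h(\alpha_k)$ therefore tends to $h_*\mu_k$. Taking $N$ large in terms of $k$, we arrange that $T_k\ge k$, that both $\alpha_k$ and $h(\alpha_k)$ satisfy 5.1(ii), and that their normalized time measures tend to $\mu$ and $\mu'$ as $k\to\infty$.

*Closing up for $X$.* A segment of $\alpha_k$ runs from $(z,0)$ to $(z',0)$, with $z$ and $z'$ in the same $D_j$. Replace its final part $\{z'\}\times[-\theta,0]$ by the straight arc from $(z',-\theta)$ to $(z,0)$. After bending these arcs slightly we obtain a link $\gamma_k$. Positions and velocities have changed by $O(1/k)$, and only inside $U$. So $(\gamma_k,T_k)$ approximates $X\mu$ along $X$.

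*Closing up for $Y$.* Outside the boxes $U'_i$, the link $h(\gamma_k)$ consists of orbit arcs of $Y$. Inside $U'_i$ it consists of $n_i$ arcs from bottom to top. Replace each by the straight arc with the same endpoints, parametrized by $s$ and slightly bent to avoid intersections. Call the result $\gamma_k'$.

After a change of time with derivative $1+O(1/k)$, this link stays within $O(1/k)$ of $h(\alpha_k)$. Its velocity differs from $Y$ by $O(1/k)$, and only inside $U'$. So $(\gamma'_k,T_k)$ approximates $Y\mu'$ along $Y$. Each $U_i'$ is covered by $O(k)$ balls of radius $1/k$, and so 5.1(ii) gives
$$n_i\le CT_k/k^2,\qquad\sum_in_i\le CT_k.\tag{6.4}$$

*Comparison.* Extend $f\circ g^{-1}$ from $\bigcup g(D_j)$ to a continuous function $\tilde f$ on $\Sigma'$, with $|\tilde f|\le\theta/2$ and $\tilde f=0$ on each $\partial D_i'$. There is a homeomorphism of $U'_i$ which fixes its boundary, preserves vertical lines, and equals $(z,s)\mapsto(z,s-\tilde f(z))$ for $|s|\le\theta'/2$. It carries $h(\gamma_k)\cap U_i'$ to a continuous braid. A further level-preserving homeomorphism, again fixed on the boundary, makes this braid piecewise linear.

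Thus $\gamma_k$ has the type of a link which differs from $\gamma'_k$ only by a change of braid in each $U_i'$. We have no control over these braids, but for $t=k/T_k$ we have $tn_i\le C/k\le2$. Corollary 3.2 and (6.4) give
$$|\rho_t(\gamma_k)-\rho_t(\gamma_k')|\le Ct\sum_in_i\le Ck.$$
Divide by $k^2$ and apply Corollary 5.10 to both sequences, taking $p$ just outside the respective flow box. ∎

**Proof of Theorem 6.1.** The function
$$\kappa(x,y)=\mathcal G(x,y)\big(X(x),X(y)\big)-\mathcal G(hx,hy)\big(Y(hx),Y(hy)\big)$$
belongs to $L^1(\mu\times\mu)$. We must show that its integral vanishes. Let $\mathcal I$ be the $\sigma$-algebra of invariant Borel sets, and let $\bar\kappa$ be the conditional expectation of $\kappa$ on $\mathcal I\otimes\mathcal I$.

Take $W$ as in Proposition 6.2, and apply that proposition to the restrictions of $\mu$ to invariant subsets of $W$. By polarization, $\kappa$ has integral zero over $E\times E'$ for all invariant $E,E'\subset W$. Hence $\bar\kappa=0$ almost everywhere on $W\times W$.

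Countably many sets $W\times W$ cover all pairs of distinct points of $\Omega$ at which $X\ne0$. The diagonal is a null set. Since $h$ takes zeros of $X$ in $\Omega$ to zeros of $Y$, the function $\kappa$ vanishes whenever $x$ or $y$ is such a zero. Therefore $\bar\kappa=0$ almost everywhere, and $\iint\kappa=\iint\bar\kappa=0$. ∎

By the ergodic theorem, the conditional expectation of the first term of $\kappa$ is the $L^1$-limit of the normalized linking integrals of long orbit segments. This is Arnold's **asymptotic linking number** $\lambda_X(x,y)$ (see [A₁], [V]). The equation $\bar\kappa=0$ thus says the following.

**Corollary 6.5.** *In Theorem 6.1 one has $\lambda_X(x,y)=\lambda_Y(hx,hy)$ for $\mu\times\mu$-almost every $(x,y)$.*

**Corollary 6.6.** *Let $X$ and $Y$ be divergence-free $C^1$ fields on smooth compact domains in $\mathbf R^3$, tangent to the boundary. Suppose that their flows are conjugate by a volume-preserving homeomorphism which extends to an orientation-preserving homeomorphism of $S^3$. Then their helicities, defined by the Gauss integral (1.2), are equal.*

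**Proof.** Extend $X$ and $Y$ to $C^1$ fields on $S^3$. Apply Theorem 6.1 with $\Omega$ the interior of the first domain and $\mu$ Lebesgue measure on $\Omega$. ∎

## §7. Some historical remarks

Applying knot invariants to long closed-up orbits is an established idea. Gambaudo and Ghys showed that the signature recovers the helicity of an ergodic field [GG₂], and Baader treated further concordance invariants [Ba]. Such invariants remain sensitive to the closing arc, so these results do not give topological invariance. The new point here is to let the parameter of $\Upsilon$ tend to zero with the reciprocal of the length of the link, and to subtract the linear term.

The behavior of $\Upsilon(t)$ on braids with at most $2/t$ strands was found by Feller and Krcatovich [FK] and developed by Feller and Hubbard [FH], in connection with the braid index. The approximate additivity of concordance invariants on braids appears in the work of Brandenbursky [Br]. The random grids of §5 come from the Federer–Fleming deformation theorem [FF].

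The plan of §6 has a model in dimension two. Entov, Polterovich and Py related the $C^0$-continuity of a quasimorphism to its vanishing on small disks [EPP]. Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith recovered the Calabi invariant as a limit of link spectral invariants [CHMSS]. The theorem of Edtmair and Seyfaddini rests on that circle of results, through the extension of the Calabi homomorphism to homeomorphisms. The proof given here does not use them.
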